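# Limits of edge-colouring models and a Thoma theorem for tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph parameter is a pointwise limit of partition functions of real edge-colouring models if and only if it is multiplicative and edge reflection positive. Every such parameter is the partition function of a unique minimal limit object, in which bundles of parallel edges carry colours of their own. We deduce a positive answer to the uniqueness question of Regts and Schrijver, and a dimension-free Positivstellensatz for tensor networks. The main tool is a structure theorem for symmetric C\*-categories without duals. The same theorem classifies the spherical functions of $(S_\infty^q,\operatorname{diag}S_\infty)$ for every $q$. The case $q=2$ is Thoma's theorem.

## 1. Introduction

Graphs are finite and may have loops and multiple edges. A *finite edge-colouring model* consists of a finite set $C$ and symmetric tensors $g_m\in(\mathbb R^C)^{\otimes m}$ for $m\ge0$. Its partition function is
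$$Z_g(G)=\sum_{\phi:E(G)\to C}\ \prod_{v\in V(G)}g_{\deg v}\big(\phi(\delta(v))\big),$$
where $\delta(v)$ lists the edges at $v$, loops twice.

For a finite set $S$, an *$S$-fragment* is a graph together with open edges labelled bijectively by $S$, each attached to a vertex. Joining equally labelled open edges of two $S$-fragments $x,y$ gives a graph $x\cdot y$. A real graph parameter $f$ is *(edge) reflection positive* if the matrix $(f(x\cdot y))_{x,y}$ is positive semidefinite for every $S$. It is *multiplicative* if $f(\emptyset)=1$ and $f(G\sqcup G')=f(G)f(G')$.

### 1.1. Previous results

The limit theory of vertex-colouring models rests on three theorems: limit objects exist, their parameters are characterized by reflection positivity (Lovász and Szegedy [9]), and they are essentially unique (Borgs, Chayes, Lovász, Sós and Vesztergombi [1]). Lovász [8] posed the problem of finding limits of edge-colouring models. The following was known.

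* Szegedy [19] characterized the partition functions of *finite* models by multiplicativity and a stronger form of reflection positivity. His condition allows vertexless edges and circles, and the value of a circle is the number of colours. Other characterizations, such as [3] and Whistler's recent theorem on mixed partition functions [21], also concern finitely many colours.
* A finite real model is determined by its partition function up to an orthogonal transformation (Schrijver [18]; see Young [22] for general tensors).
* Regts and Schrijver [17] allowed symmetric tensors $h_k\in H^{\otimes k}$ over a real Hilbert space $H$. We call these *Hilbert models*. They showed that Hilbert models represent the limits of norm-bounded sequences on *simple* graphs, and asked whether the limit is unique.

Hilbert models do not suffice for multigraphs. Let $g_2$ be diagonal, with $N$ entries $(2N)^{-1/2}$ and $N$ entries $-(2N)^{-1/2}$. The limit is $1$ on the 2-cycle and $0$ on the 4-cycle, which is impossible for a Hilbert model.

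### 1.2. The limit objects

A *cable system* $K$ assigns a real Hilbert space $K[B]$ to each nonempty finite set $B$, and an isometric isomorphism to each bijection, functorially. Equivalently, it is a sequence of orthogonal representations of $S_1,S_2,\dots$. Put
$$F_K[S]=\bigoplus_{\pi\text{ a partition of }S}\ \bigotimes_{B\in\pi}K[B],\qquad F_K[\emptyset]=\mathbb R .$$
Tensor products of Hilbert spaces are always completed.

A *cable model* $(K,h)$ consists of $S_k$-invariant vectors $h_{k,l}\in F_K[\{1,\dots,k\}]$ for all $k,l\ge0$. To evaluate it on $G$, place $h_{k,l}$ at each vertex with $k$ non-loop edges and $l$ loops, and delete the loops. A *cabling* is a partition of the remaining edges into *cables*, each consisting of edges with the same two ends. A cabling induces a partition of the edges at each vertex, and so selects one component of the vector there. Contract these components, using the inner product of $K[B]$ along each cable $B$. The sum over all cablings is $Z_h(G)$.

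The model is *minimal* if no proper closed subsystem $K'\subset K$ has all $h_{k,l}$ in $F_{K'}$. Every model restricts to a minimal one, with separable spaces: take the subsystem generated by the contractions of the components of the $h_{k,l}$ against vectors in all factors but one.

### 1.3. Results

**Theorem A.** *For a real graph parameter $f$ the following are equivalent.*

*(a) $f$ is a pointwise limit of partition functions of finite edge-colouring models.*

*(b) $f$ is multiplicative and reflection positive.*

*(c) $f=Z_h$ for a cable model $(K,h)$.*

*Moreover, two minimal cable models have the same partition function if and only if an isometric isomorphism of cable systems carries one to the other.*

No rank, growth or boundedness condition is assumed. The theorem also applies to parameters of loopless graphs, by extending them by zero.

The *support* of a Hilbert model $h$ is the smallest closed subspace $H_0$ with $h_k\in H_0^{\otimes k}$ for all $k$.

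**Theorem B.** *If two Hilbert models $h,h'$ on $H$ have the same partition function on simple graphs, then an isometry between their supports carries $h$ to $h'$. In particular, there are $U_n\in O(H)$ with $\|U_nh_k-h'_k\|\to0$ for every $k$.*

Thus the map $\pi/{\sim}$ of [17] is one-to-one, which answers the question asked there. By the compactness and continuity theorems of [17], it is a homeomorphism onto its image.

Let $\mathcal Q$ be the real algebra spanned by loopless graphs, with disjoint union as product. Let $\Sigma\subset\mathcal Q$ consist of the finite sums of elements $x\cdot x$, where each $x$ is a real combination of loopless $S$-fragments for some $S$. Let $\Theta_k$ be two vertices joined by $k$ edges, so that $Z_g(\Theta_k)=\|g_k\|^2$. The following is the edge analogue of the Positivstellensatz of [10].

**Corollary C.** *An element $a\in\mathcal Q$ satisfies $Z_g(a)\ge0$ for all finite models with all $\|g_k\|\le1$ if and only if*
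$$a+\varepsilon\in\Sigma+\sum_k(1-\Theta_k)\Sigma\qquad\text{for every }\varepsilon>0 .$$

The last result needs two extensions of the definitions. A *sorted set* is a set with a map to a fixed set of sorts, and bijections of sorted sets must preserve sorts. A *super cable system* assigns complex $\mathbb Z/2$-graded Hilbert spaces to nonempty sorted finite sets, and even unitaries to bijections. We define $F_K$ as before, with the usual sign when odd factors are exchanged.

Fix a nonempty sorted finite set $\Omega$ and a subgroup $\Gamma\le\operatorname{Aut}\Omega$. Put
$$\Omega_n=\{1,\dots,n\}\times\Omega,\qquad \mathbf G=\bigcup_n\operatorname{Aut}\Omega_n,\qquad \mathbf L=\bigcup_n\Gamma\wr S_n\subset\mathbf G .$$
A *spherical function* is a function $g\mapsto\langle gv,v\rangle$, where $v$ is an $\mathbf L$-fixed unit vector in an irreducible unitary representation of $\mathbf G$.

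**Theorem D.** *The spherical functions of $(\mathbf G,\mathbf L)$ are exactly the functions*
$$\varphi_\psi(g)=\langle g\,\psi^{\otimes n},\psi^{\otimes n}\rangle_{F_K[\Omega_n]}\qquad(g\in\operatorname{Aut}\Omega_n),$$
*where $K$ is a super cable system and $\psi\in F_K[\Omega]$ is an even $\Gamma$-invariant unit vector. The minimal pair $(K,\psi)$ is unique up to isomorphism. Every spherical function is a pointwise limit of those for which $K$ is finite-dimensional and vanishes on sets of size at least two.*

If $\Omega$ has $q$ elements of distinct sorts, the pair is $(S_\infty^q,\operatorname{diag}S_\infty)$. For $q=2$, Schmidt decomposition gives
$$\psi=\sum_i\sqrt{\alpha_i}\,e_i\otimes e_i'+\sum_j\sqrt{\beta_j}\,o_j\otimes o_j'+\psi_\Omega,$$
with $e_i,e_i'$ even, $o_j,o_j'$ odd and $\psi_\Omega\in K[\Omega]$. This is Thoma's classification of the characters of $S_\infty$ [20], with $\gamma=\|\psi_\Omega\|^2$.

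Olshanski [16] and Okounkov [15] developed the theory for $|\Omega|=2$, and Nessonov [14] treated Young subgroups. For $q\ge3$, Neretin [12] constructed the functions for which $K$ is concentrated on singletons. The description of all spherical functions is left as a conjecture in [13, §3]. To my knowledge, no classification was known for any $q\ge3$.

### 1.4. Method and scope

Reflection positivity produces a symmetric C\*-category. Its objects need not have duals, so the Doplicher–Roberts theorem does not apply to it directly. We show that its dualizable subobjects nevertheless control all contractions, and that the ways in which a vector splits are indexed by set partitions.

The spectral estimate in Lemma 3.2 adapts an idea from Okounkov's proof of Thoma's theorem [15]. Section 7 uses the semigroup method of Olshanski and Neretin. Sums over partitions like $F_K$ also occur in Kallenberg's representation of rotatable arrays [6, Ch. 8].

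We do not treat sequences that converge only on simple graphs and have unbounded norms, such as $g_2=N^{-1/3}I_N$.

## 2. Networks and finite approximation

For disjoint $I,J$, identify $F_K[I]\otimes F_K[J]$ with the sum of those summands of $F_K[I\sqcup J]$ in which $I$ is a union of blocks. We call $\xi\eta=\xi\otimes\eta$ the *product*. Then $K[S]$ is the orthogonal complement in $F_K[S]$ of all products with $I,J\ne\emptyset$.

Let $K$ be a real cable system. A *network* is a loopless $S$-fragment with a vector $\xi_v\in F_K[\delta(v)]$ at each vertex. Its *value* in $F_K[S]$ is the sum over cablings as above. A cable may now also be a set of open edges at one vertex, and such cables are left uncontracted.

For $\xi\in F_K[I\sqcup J]$ and $\eta\in F_K[J\sqcup L]$, write $\xi\circ_J\eta$ for the value of the two-vertex network joined along $J$. It is obtained by projecting to $F_K[I]\otimes F_K[J]$ and $F_K[J]\otimes F_K[L]$, and contracting $F_K[J]$. We use two facts.

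**(N1)** Replacing an induced subnetwork by a single vertex carrying its value does not change the value of a network. Indeed, a cabling of the original network is the same as a pair of cablings, of the subnetwork and of the new network, that agree on their common edges.

**(N2)** The value has norm at most $\prod_v\|\xi_v\|$. This follows from (N1) and the Cauchy–Schwarz bound $\|\xi\circ_J\eta\|\le\|\xi\|\|\eta\|$. By multilinearity, values are continuous in the $\xi_v$, with estimates independent of $K$.

**Proposition 2.1.** *Condition (c) of Theorem A implies (a).*

*Proof.* It suffices to approximate $Z_h$ on finitely many graphs. Only finitely many $h_{k,l}$ matter. By (N2), we may assume that each $K[B]$ is finite-dimensional and that $K[B]=0$ for large $B$.

*Removing cables.* For a Euclidean space $W$ of large dimension, $W^{\otimes k}$ contains as many copies of the regular representation of $S_k$ as we wish. So there are isometric embeddings $K[B]\subset W^{\otimes B}$ compatible with bijections. Put $V=W\otimes\mathbb R^N$ and
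$$\iota_N\xi=N^{-1/2}\sum_{i=1}^N\xi\otimes e_i^{\otimes B}\in V^{\otimes B}\qquad(\xi\in K[B]).\tag{2.1}$$
Extend this linearly and multiplicatively to equivariant maps $\iota_N:F_K[S]\to V^{\otimes S}$.

Expand the ordinary contraction of the tensors $\iota_Nh_{k,l}$ over a loopless graph. There is one term for each choice of a partition $\pi_v$ of $\delta(v)$ at every vertex $v$. Split each $v$ into one vertex for each block of $\pi_v$, and suppose the resulting graph has $n$ vertices and $c$ components. The term equals $N^{c-n/2}$ times a number independent of $N$.

Every component has at least two vertices. Hence the term tends to zero unless every component has exactly two. That happens precisely when the $\pi_v$ come from a cabling, and the term is then the contribution of that cabling. We may therefore assume that all $h_{k,l}$ are ordinary symmetric tensors over a Euclidean space $V$.

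*Restoring loops.* In a finite model, a vertex of degree $m$ with $l$ loops carries the partial trace $\operatorname{tr}^lg_m$. By (N2), it suffices to find $g_m$ over $V\oplus\mathbb R^N$ with $\|\operatorname{tr}^lg_m-h_{m-2l,l}\|\to0$ for all $l\le m/2$.

Identify symmetric tensors with homogeneous polynomials in $(x,y)\in V\oplus\mathbb R^N$, keeping the tensor norm, which is submultiplicative. In degree $m$, the map $\operatorname{tr}^l$ is a positive multiple of $\Delta^l$, with a constant independent of $N$. Put $t=|y|^2/(2N)$. Then
$$\|t\|=\frac1{2\sqrt N},\qquad \Delta t^j=j\Big(1+\frac{2(j-1)}N\Big)t^{j-1}.$$
Take $g_m=\sum_j u_j(x)t^j/j!$, where $u_j$ is homogeneous of degree $m-2j$ and independent of $N$. Then, in norm,
$$\Delta^lg_m=\sum_{j\le l}\binom lj\Delta^{l-j}u_j+o(1).$$
This system is triangular in the $u_j$, so the limits can be prescribed arbitrarily. ∎

## 3. A structure theorem

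### 3.1. Statement and background

A *C\*-prop* will mean a symmetric monoidal C\*-category $\mathcal C$ with the following properties. Its objects are the sorted finite sets, and its tensor product is disjoint union. Bijections act as unitary morphisms, compatibly with composition and disjoint union, and supply the monoidal constraints and the symmetry. Finally, $\operatorname{End}(\emptyset)=\mathbb C$.

A *vector* is a morphism out of $\emptyset$. We usually suppress reorderings of tensor factors. Two composites with the same wiring diagram are equal [5].

A *Fock representation* of $\mathcal C$ consists of a super cable system $K$ and a linear \*-functor $\Phi$ with $\Phi(S)=F_K[S]$. Morphisms must act by even operators, bijections must act in the natural way, and
$$\Phi(a\otimes b)(\xi\eta)=(\Phi(a)\xi)(\Phi(b)\eta).$$
For a vector $x:\emptyset\to S$ we regard $\Phi(x)$ as an element of $F_K[S]$. We call $\Phi$ *minimal* if these elements do not all lie in $F_{K'}$ for any proper closed subsystem $K'$.

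Adjoin to $\mathcal C$ finite direct sums and the ranges $(X,p)$ of projections $p\in\operatorname{End}(X)$. For vectors $x:\emptyset\to X\otimes W$ and $y:\emptyset\to Y\otimes W$, define
$$[x,y]_W=(1_X\otimes y^*)(x\otimes1_Y):Y\to X .$$
For ordinary Hilbert spaces this is the partial trace of $xy^*$ over $W$. In general,
$$[x,y]_W^*=[y,x]_W,\qquad\|[x,y]_W\|\le\|x\|\|y\|.$$

An object $P$ is *finite* if it has a conjugate. This means that there are an object $\bar P$ and vectors $u,u':\emptyset\to P\otimes\bar P$ with
$$[u,u']_{\bar P}=1_P,\qquad[u',u]_P=1_{\bar P}.$$
Finite objects are closed under direct sums, tensor products, subobjects and conjugates, and the morphism spaces between them are finite-dimensional [7]. We use the following theorem of Doplicher and Roberts [2]; see [11] for a self-contained treatment.

> **Theorem DR.** Let $\mathcal T$ be an essentially small symmetric monoidal C\*-category with direct sums, subobjects and conjugates, whose unit has endomorphism algebra $\mathbb C$. Then $\mathcal T$ has a *fibre functor*: a faithful symmetric monoidal \*-functor, with unitary structure maps, to finite-dimensional super Hilbert spaces. Any two fibre functors are related by a unitary monoidal natural isomorphism.

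The graded statement follows from the ungraded one by the usual change of sign of the symmetry; the grading is given by the twist.

Call a projection $p$ on $X$ *finite* if $(X,p)$ is finite. If $a:R\to X$ has finite source, then $a^*a$ has finite spectrum. So $a$ has a polar decomposition and a finite range projection. Taking $R=(X,p)\oplus(X,q)$ shows that the finite projections on $X$ form a directed set. Limits over finite projections refer to this directed set.

A conjugate is a subobject of a finite direct sum of sets $J_i$. Hence every finite projection on a set $I$ is a finite sum
$$p=\sum_i[u_i,u_i']_{J_i},\qquad u_i,u_i':\emptyset\to I\sqcup J_i.\tag{3.1}$$

Call a Fock representation *exhaustive* if, for every $S$, the ranges of the $\Phi(p)$ with $p$ finite have dense union in $F_K[S]$.

**Theorem 3.1.** *Every C\*-prop has an exhaustive Fock representation. It is unique up to an isomorphism of super cable systems intertwining the representations. Every minimal Fock representation is exhaustive.*

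### 3.2. Two lemmas on contractions

**Lemma 3.2.** *Let $x:\emptyset\to X\otimes Y$ and $\rho=[x,x]_Y\in\operatorname{End}(X)$. As $p$ runs through the finite projections on $X$, we have $\|\rho(1-p)\|\to0$. Moreover, for every $y:\emptyset\to X\otimes Y'$,*
$$\big\|[((1-p)\otimes1)x,\;y]_X\big\|\to0.$$

*Proof.* The element $\rho$ is self-adjoint. For a continuous real function $g$, put $x_g=(g(\rho)\otimes1)x$. There is a positive measure $\nu$ of mass $\|x\|^2$ with $\|x_g\|^2=\int g^2\,d\nu$. Since $[x_g,x_g]_Y=\rho\, g(\rho)^2$, every $\lambda$ in the spectrum of $\rho$ satisfies
$$|\lambda|\,g(\lambda)^2\le\|\rho\, g(\rho)^2\|\le\int g^2\,d\nu.$$
Letting $g$ decrease to the indicator of $\lambda$ gives $\nu(\{\lambda\})\ge|\lambda|$. So the spectrum can accumulate only at $0$. The same holds for $\rho'=[x,x]_X\in\operatorname{End}(Y)$.

We have $(\rho\otimes1)x=(1\otimes\rho')x$. Indeed, on both sides $x^*$ receives its $X$-input from one copy of $x$ and its $Y$-input from another. For $\lambda\ne0$, the spectral projections $p_\lambda$ of $\rho$ and $p'_\lambda$ of $\rho'$ therefore satisfy
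$$x_\lambda:=(p_\lambda\otimes1)x=(1\otimes p'_\lambda)x.$$
It follows that $[x_\lambda,x_\lambda]_Y=\lambda p_\lambda$ and $[x_\lambda,x_\lambda]_X=\lambda p'_\lambda$. Thus $u=x_\lambda$ and $u'=x_\lambda/\lambda$ show that $p_\lambda$ is finite. If $p\ge\sum_{|\lambda|>\varepsilon}p_\lambda$, then $\|\rho(1-p)\|\le\varepsilon$. This proves the first claim.

For $z=((1-p)\otimes1)x$, comparison of wiring diagrams gives
$$[z,y]_X^*\,[z,y]_X=\big[([z,z]_Y\otimes1)y,\;y\big]_X .$$
The norm of this is at most $\|(1-p)\rho(1-p)\|\,\|y\|^2$, which tends to zero. ∎

**Lemma 3.3.** *Let $A,B,C$ be disjoint, and let $p,q$ be finite projections on $A\sqcup B$ and $A\sqcup C$. As $e$ runs through the finite projections on $A$, we have $\|p(1-e)q\|\to0$, where all morphisms are extended by identities to $A\sqcup B\sqcup C$.*

*Proof.* Write $p=[u,u']_{\bar P}$ and $q=[v,v']_{\bar Q}$. In the diagram of $p(1-e)q$, the boxes $v$ and $u'^*$ are joined only along $A$, through $1-e$. The diagram is therefore a composite of three morphisms, each tensored with an identity: first $u$, then
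$$[((1-e)\otimes1)v,\;u']_A:B\otimes\bar P\to C\otimes\bar Q,$$
and then $v'^*$. The middle morphism tends to zero by Lemma 3.2. ∎

### 3.3. Existence

Let $\omega$ be a fibre functor on the finite objects.

**Step 1: extending $\omega$.** Let $\mathcal H[S]$ be the completed inductive limit of the spaces $\omega(S,p)$, over finite $p$. Given $a:S\to T$ and a finite $p$ on $S$, choose a finite $q$ with $qap=ap$. Define $\Phi(a)$ on $\omega(S,p)$ as
$$\omega(qap):\omega(S,p)\to\omega(T,q).$$
These maps are consistent and have norm at most $\|a\|$. They define a \*-functor $\Phi$. For finite $p$, the operator $\Phi(p)$ is the projection onto $\omega(S,p)$.

The structure maps of $\omega$ give isometric products $\mathcal H[I]\otimes\mathcal H[J]\to\mathcal H[I\sqcup J]$. They are associative, supercommutative and natural for all morphisms, and $\mathcal H[\emptyset]=\mathbb C$. It remains to identify $\mathcal H$ with some $F_K$.

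**Step 2: splitting projections.** For $I\subset S$, let $E_I$ be the projection of $\mathcal H[S]$ onto $\mathcal H[I]\otimes\mathcal H[S\setminus I]$. Thus $E_I=E_{S\setminus I}$ and $E_\emptyset=1$. We claim that
$$E_I=\lim_p\Phi(p\otimes1_{S\setminus I})\quad\text{strongly, over finite }p\text{ on }I.\tag{3.2}$$

Put $P=(I,p)$ and $Y=S\setminus I$. By the conjugate equations, every $a:R\to P\otimes Y$ has the form $(1_P\otimes b)(u\otimes1_R)$ with $b:\bar P\otimes R\to Y$. If $R$ is finite, then $b$ has a finite range projection $q$, and so $a=(1\otimes q)a$. Apply this to $a=(p\otimes1)e$ for all finite projections $e$ on $S$. It shows that the range of $\Phi(p\otimes1)$ is $\omega(P)\otimes\mathcal H[Y]$, which proves (3.2).

**Step 3: the splitting projections commute.** If $A,B$ are disjoint, (3.2) shows that $E_A$ and $E_B$ commute and that $E_AE_B\le E_{A\cup B}$. Applying this to $A$ and $S\setminus(A\cup B)$ shows that $E_A$ commutes with $E_{A\cup B}$ and that
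$$E_AE_{A\cup B}\le E_{S\setminus B}=E_B.$$
Hence $E_AE_{A\cup B}=E_AE_B$.

For arbitrary $I,J\subset S$, put $A=I\cap J$, $B=I\setminus J$ and $C=J\setminus I$. Lemma 3.3 and (3.2) give $E_I(1-E_A)E_J=0$. Therefore
$$E_IE_J=(E_IE_A)(E_AE_J)=E_AE_BE_C .$$
So all the $E_I$ commute, and $E_IE_J\le E_{I\cap J}$.

**Step 4: partitions.** Decompose $\mathcal H[S]$ into joint eigenspaces of the $E_I$. On a nonzero joint eigenspace, the sets $I$ with $E_I=1$ are closed under complements and intersections. They are therefore the unions of blocks of a partition $\pi$. Thus $\mathcal H[S]=\bigoplus_\pi\mathcal H[S]_\pi$. Let $K_\omega[B]\subset\mathcal H[B]$ be the summand of the one-block partition. It is the orthogonal complement of all proper products.

The space $\mathcal H[S]_\pi$ consists of the vectors that are fixed by $E_B$ for every $B\in\pi$, and killed by $E_I$ whenever $\emptyset\ne I\subsetneq B\in\pi$. By (3.2), the range of $\prod_{B\in\pi}E_B$ is $\bigotimes_{B\in\pi}\mathcal H[B]$. Again by (3.2), for $I\subset B$ the operator $E_I$ acts on this range as the corresponding projection of the factor $\mathcal H[B]$. Hence
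$$\mathcal H[S]_\pi=\bigotimes_{B\in\pi}K_\omega[B].$$
So the product identifies $F_{K_\omega}$ with $\mathcal H$, and $\Phi$ is an exhaustive Fock representation.

### 3.4. Uniqueness

**Lemma 3.4.** *Let $(K,\Phi)$ be any Fock representation, let $p$ be a finite projection on $I$, and put $H_p=\operatorname{ran}\Phi(p)$. Then $\operatorname{ran}\Phi(p\otimes1_L)=H_p\otimes F_K[L]$. Consequently $\Phi$ induces a fibre functor on the finite objects.*

*Proof.* Consider a term $[u,u']_J$ of (3.1). The operator $\Phi([u,u']_J\otimes1_L)$ first multiplies by $\Phi(u)$, on $J$ and a new copy of $I$. It then applies the adjoint of multiplication by $\Phi(u')$, on $J$ and the original $I$. This adjoint kills every summand having a block that meets both the original $I$ and $L$. So the projection $\Phi(p\otimes1_L)$ vanishes on the orthogonal complement of $F_K[I]\otimes F_K[L]$. On that subspace it equals $\Phi(p)\otimes1$. This proves the first claim.

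Every finite object is a direct sum of simple ones, and each simple one is isomorphic to some $(I,p)$. So the structure maps of $\Phi$ are unitary on finite objects. The conjugate equations then make the identity of $\Phi(P)$ Hilbert–Schmidt, so $\Phi(P)$ is finite-dimensional. If $P\ne0$, the unit is a subobject of $P\otimes\bar P$, so $\Phi(P)\ne0$. This gives faithfulness. ∎

Apply §3.3 to the fibre functor $\omega$ of Lemma 3.4. The resulting space $F_{K_\omega}[S]$ is the closure of $\bigcup_pH_p$ in $F_K[S]$. The inclusion
$$F_{K_\omega}\subset F_K\tag{3.3}$$
respects products and all morphisms. If $\Phi$ is exhaustive, it is an equality.

By Theorem DR, two exhaustive representations are therefore related by even unitaries that respect products and morphisms. These unitaries preserve the orthogonal complements of the proper products. So they come from an isomorphism of super cable systems.

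To treat minimal representations, we show that (3.3) always maps $K_\omega$ into $K$. Let $\xi\in F_K[A\sqcup B]$ be homogeneous. Form $\xi^{\otimes3}$ on three copies $A_i\sqcup B_i$, and let $\gamma$ permute the $A_i$ cyclically while fixing the $B_i$. Let $\sum_js_j\,a_j\otimes b_j$ be a homogeneous Schmidt decomposition of the projection of $\xi$ to $F_K[A]\otimes F_K[B]$. Then
$$\langle\gamma\,\xi^{\otimes3},\xi^{\otimes3}\rangle=\sum_js_j^6.\tag{3.4}$$
Indeed, a partition occurring in both vectors has every $A_i$ and $B_i$ as a union of blocks, so only the projection of $\xi$ contributes. Orthogonality then leaves only the terms $(a_j\otimes b_j)^{\otimes3}$. Each of these is mapped to plus or minus itself by $\gamma$, and the sign is plus because $\gamma^3=1$.

The left side of (3.4) is the same whether it is computed in $F_{K_\omega}$ or in $F_K$. For homogeneous $\xi\in K_\omega[A\sqcup B]$ with $A,B\ne\emptyset$, it vanishes. So $\xi$ is orthogonal to all proper products in $F_K$. Hence $K_\omega\subset K$.

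Every vector $x$ has a finite range projection, so $\Phi(x)\in F_{K_\omega}$. If $\Phi$ is minimal, this forces $K_\omega=K$, and $\Phi$ is exhaustive. Theorem 3.1 is proved. ∎

### 3.5. Completing a category of diagrams

**Lemma 3.5.** *Let $\mathcal D$ satisfy the algebraic axioms of a C\*-prop, with no norm given. Suppose that*

1. *$x^*x\ge0$ for every vector $x$;*
2. *$\mathcal D$ is generated, as a linear monoidal \*-category, by bijections and by morphisms $a$ such that $aa^*=[x,x]_J$ for some vector $x$ and set $J$.*

*Then $\mathcal D$ maps with dense image to a C\*-prop $\mathcal C$, and every Fock representation of $\mathcal D$ extends to $\mathcal C$.*

*Proof.* Put $\|a\|=\sup_\Lambda\|\Lambda(a)\|$, over all linear \*-functors $\Lambda$ from $\mathcal D$ to inner product spaces. In every such functor, bijections act unitarily, and $x\otimes1_L$ has norm at most $(x^*x)^{1/2}$. So $[x,x]_J\otimes1_L$ has norm at most $x^*x$. By (2), the supremum is finite for every morphism.

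By (1), the spaces $\operatorname{Hom}(\emptyset,S)$ modulo null vectors give one such functor. Hence $\|1_\emptyset\|=1$. Since $\Lambda(-\otimes1_L)$ is again such a functor, $\|a\otimes1_L\|\le\|a\|$, so the tensor product is continuous. Divide by the morphisms of norm zero and complete. Fock representations are contractive by the definition of the norm, so they extend. ∎

## 4. Proof of Theorem A

For a finite model, $Z_g(x\cdot y)$ is the inner product of the tensors represented by $x$ and $y$. So $Z_g$ is reflection positive, and it is clearly multiplicative. Both properties pass to limits, so (a) implies (b). In view of Proposition 2.1, it remains to prove that (b) implies (c), and uniqueness. Let $f$ satisfy (b). There is only one sort in this section.

### 4.1. The category

A *diagram* from $J$ to $I$ is a graph with open ends labelled by $I\sqcup J$. Here we also allow vertexless wires, provided that each joins an element of $J$ to an element of $I$. Composition is gluing, which creates no circles and no new loops. The tensor product is disjoint union, and the adjoint exchanges inputs and outputs.

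Take complex linear combinations, and replace every component $G$ without open ends by the scalar $f(G)$. This gives a category $\mathcal D$ with $\operatorname{End}(\emptyset)=\mathbb C$. By multiplicativity, every graph $G$ equals the scalar $f(G)$ in $\mathcal D$.

The vectors of $\mathcal D$ are the combinations of fragments, so reflection positivity gives condition (1) of Lemma 3.5. For $x:\emptyset\to I\sqcup J$, let $x^\flat:J\to I$ be the same combination of fragments, with $J$ regarded as inputs. Then
$$x^\flat(y^\flat)^*=[x,y]_J.\tag{4.1}$$
Up to bijections, every diagram has the form $x^\flat\otimes1_L$. So condition (2) holds too. Let $\mathcal C$ be the completion.

By (4.1), $\|x^\flat\|\le\|x\|$, so $\flat$ extends to the vectors of $\mathcal C$. Complex conjugation of coefficients is isometric and also extends. Call its fixed points *real*. The real finite projections are cofinal, because the range projection of $p+\bar p$ is real and finite whenever $p$ is finite.

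Let $s$ exchange the two factors of a tensor product. The following identities hold for diagrams, and hence for all real morphisms and vectors:
$$((a\otimes b)x)^\flat=a\,x^\flat b^*,\qquad(sx)^\flat=(x^\flat)^*,\qquad(x\otimes y)^\flat=x^\flat\otimes y^\flat.\tag{4.2}$$
Likewise, for real $x:\emptyset\to I\sqcup J$, $y:\emptyset\to J\sqcup L$ and $w:\emptyset\to J\sqcup J$,
$$x\circ_Jy:=(x^\flat\otimes1)y=(1\otimes(y^\flat)^*)x,\tag{4.3}$$
$$(w^*\otimes1)(1\otimes w)=(w^\flat w^\flat)^*,\qquad(1\otimes w^*\otimes1)(x\otimes y)=(x^\flat w^\flat\otimes1)y.\tag{4.4}$$
For fragments, $x\circ_Jy$ is their gluing along $J$.

### 4.2. The real structure

Let $p$ be a real finite projection on $J$. Equations (3.1), (4.1) and (4.2), applied to real and imaginary parts, give $p=w^\flat$ for a real vector $w$. Put $u_p=(p\otimes p)w$, so that $u_p^\flat=p$.

By (4.3), $(x^\flat\otimes1)u_p=(1\otimes p)x$. Thus a real vector $x$ fixed by $1\otimes p$ is determined by $x^\flat$. In particular $u_p$ does not depend on $w$, and (4.2) gives
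$$su_p=u_p,\qquad u_{p\otimes q}=u_p\otimes u_q,\qquad(a\otimes1)u_p=(1\otimes a^*)u_q\tag{4.5}$$
for real finite $p,q$ and real $a=qap$. By (4.4), we also have $(u_p^*\otimes1)(1\otimes u_p)=p$.

Let $(K,\Phi)$ be an exhaustive Fock representation of $\mathcal C$. By Lemma 3.4, $\Phi(u_p)\in H_p\otimes H_p$. Let $M$ be its matrix in a homogeneous orthonormal basis. Since $\Phi(u_p)$ is even, $M$ has an even and an odd diagonal block. The identity $(u_p^*\otimes1)(1\otimes u_p)=p$ says that $\bar MM=1$. The identity $su_p=u_p$ says that $M^T=M$ on the even block and $M^T=-M$ on the odd block.

On the odd block we would get $M^*M=-1$. So $H_p$ is purely even and $M$ is a symmetric unitary matrix. Such a matrix defines an antiunitary involution. Hence $H_p$ has a unique real form whose orthonormal bases $(e_i)$ satisfy
$$\Phi(u_p)=\sum_ie_i\otimes e_i.\tag{4.6}$$

The last identity in (4.5) says that $\Phi(a)$ has a real matrix in these bases. Taking $a=p\le q$ shows that the real forms are consistent. They therefore give a real form of each $F_K[S]$, preserved by all real morphisms. By the middle identity in (4.5), products of real elements are real. Since $K[B]$ is the orthogonal complement of the proper products, $K$ is the complexification of a real cable system $K^{\mathbb R}$. For real vectors $x$ we have $\Phi(x)\in F_{K^{\mathbb R}}$.

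### 4.3. Existence of the model

Let $x,y$ be as in (4.3). Since $(x^\flat)^*x^\flat=[x,x]_I$, Lemma 3.2 gives $x^\flat p\to x^\flat$ over the real finite projections $p$ on $J$. By (4.4),
$$x\circ_Jy=\lim_p\,(1\otimes u_p^*\otimes1)\big((1\otimes p)x\otimes(p\otimes1)y\big).$$
Apply $\Phi$. By Lemma 3.4 and (4.6), the term indexed by $p$ is obtained by projecting $\Phi(x)$ to $F_K[I]\otimes H_p$ and $\Phi(y)$ to $H_p\otimes F_K[L]$, and contracting $H_p$. Since $\Phi$ is exhaustive,
$$\Phi(x\circ_Jy)=\Phi(x)\circ_J\Phi(y).$$

Let $h_{k,l}$ be the image under $\Phi$ of the one-vertex fragment with $k$ open edges and $l$ loops. It is $S_k$-invariant. Every graph is built by gluing on one such fragment at a time. By (N1), $f(G)=\Phi(G)=Z_h(G)$. This proves (c).

### 4.4. Uniqueness of the model

Let $(K,h)$ be a minimal cable model with $Z_h=f$. For a diagram $a:J\to I$ and $\xi\in F_K[J]$, attach a new vertex carrying $\xi$ to the inputs of $a$. At the other vertices place the appropriate $h_{k,l}$ and delete the loops. Define $\Phi(a)\xi$ as the value of this network.

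By (N1) and (N2), complexification gives a Fock representation of $\mathcal D$. Adjoints are respected because an inner product is the value of a two-vertex network. This representation extends to $\mathcal C$. It is minimal, and hence exhaustive.

Here $\Phi(x^\flat)\eta=\Phi(x)\circ_J\eta$ for real $x$ and $\eta$. So $\Phi(u_p)$ is the tensor of the identity of $H_p$ with respect to the given real structure. The real form defined by (4.6) is therefore the given one.

Given two minimal models for $f$, Theorem 3.1 provides an isomorphism of their Fock representations. It preserves every $\Phi(u_p)$, so it is real. It also preserves every $h_{k,l}$. Conversely, isomorphic models clearly have the same partition function. ∎

## 5. Simple graphs: proof of Theorem B

We show that, for Hilbert models, simple graphs determine all loopless graphs.

Let $Q_d$ be the $d$-dimensional cube graph, and let $X_d$ be $Q_d$ with one open edge at each vertex. For a symmetric tensor $g$ of order $d+1$, let $X_d(g)$ be the value of $X_d$ with $g$ at every vertex. For $\xi\in H$,
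$$\langle X_d(g),\xi^{\otimes2^d}\rangle=Z_{g(\xi,\cdot)}(Q_d),\qquad Z_g(Q_{d+1})=\|X_d(g)\|^2.\tag{5.1}$$
By induction on $d$, it follows that $Z_g(Q_d)\ne0$ for every nonzero symmetric tensor $g$ of order $d$. The case $d=0$ is trivial.

Let $a_1,a_2,\dots$ enumerate the $\{1,2\}$-fragments that are simple graphs once the open edges are removed. This class is closed under reversal and concatenation. Inserting such a fragment into every edge of a loopless graph produces a simple graph. Each $a_n$ has a value $a_n(h)$, which we regard as an operator on $H$.

*Claim: if $a_n(h)\xi=0$ for all $n$, then $\xi$ is orthogonal to the support $H_0$ of $h$.*

Otherwise $h_k(\xi,\cdot)\ne0$ for some $k\ge1$. By (5.1), the contraction of $X_{k-1}(h_k)$ with $\xi$ in its first open edge is nonzero. Glue two copies of $X_{k-1}$ along all their other open edges. The result is some $a_n$, and $\langle a_n(h)\xi,\xi\rangle$ is the squared norm of that contraction. This proves the claim.

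Choose $c_n>0$ with $\sum_nc_n(\|a_n(h)\|^2+\|a_n(h')\|^2)\le1$, and put
$$T(h)=\sum_nc_n\,a_n(h)^*a_n(h),\qquad T_m(h)=1-(1-T(h))^m .$$
By the spectral theorem and the claim, $T_m(h)$ converges strongly to a projection that fixes $H_0$.

Let $G$ be loopless. Insert $T_m(h)$ into every edge of $G$, and absorb it into the tensor at one end. The vertex tensors converge in norm to the original ones. By (N2), the value tends to $Z_h(G)$. The same holds for $h'$.

The polynomial $1-(1-t)^m$ has no constant term. So for fixed $m$, this value is a limit of linear combinations of values of $Z_h$ on simple graphs, with the same coefficients for $h$ and $h'$. Hence $Z_h(G)=Z_{h'}(G)$.

Regard $h$ as a minimal cable model, with $K[B]=H_0$ for $|B|=1$ and $K[B]=0$ otherwise, and with $h_{k,0}=h_k$ and $h_{k,l}=0$ for $l>0$. Do the same for $h'$. Theorem A gives an isometry $U$ from $H_0$ onto $H_0'$ with $Uh=h'$.

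Finally, exhaust the separable space $H_0$ by increasing finite-dimensional subspaces, and extend the restrictions of $U$ to operators $U_n\in O(H)$. Then $U_n\to U$ strongly on $H_0$, so $U_nh_k\to h_k'$ in norm. ∎

## 6. Inequalities: proof of Corollary C

Sufficiency is immediate. For necessity, put $\mathcal M=\Sigma+\sum_k(1-\Theta_k)\Sigma$. The cone $\Sigma$ contains all squares and is closed under products. So $\mathcal M$ is a quadratic module, and $\Sigma\mathcal M\subset\mathcal M$.

We claim that $1-z\cdot z\in\mathcal M$ for every loopless fragment $z$. This is clear if $z$ has at most one vertex. Otherwise write $z=x\circ_Jy$ with smaller fragments $x,y$. Put $w=x\sqcup y$, and let $\sigma$ exchange its two copies of $J$. Then $z\cdot z=w\cdot\sigma w$, and so
$$1-z\cdot z=(1-x\cdot x)+(x\cdot x)(1-y\cdot y)+\tfrac12(w-\sigma w)\cdot(w-\sigma w).$$
The claim follows by induction.

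In particular, $1\pm G=\frac12\big((1\pm G)^2+1-G^2\big)\in\mathcal M$ for every loopless graph $G$. So $\mathcal M$ is archimedean: each $b\in\mathcal Q$ has $N+b\in\mathcal M$ for some $N$. Jacobi's theorem [4] states that an archimedean quadratic module in a commutative real algebra contains every element that is strictly positive at all real characters nonnegative on the module.

Let $f$ be such a character. Extended by zero to graphs with loops, it is multiplicative and reflection positive. By Theorem A, $f=\lim_nZ_{g^n}$ for finite models $g^n$, and $\|g_k^n\|^2\to f(\Theta_k)\le1$. Dividing $g_k^n$ by $\max(1,\|g_k^n\|)$ does not change the limit. Thus $f(a)\ge0$, and Jacobi's theorem gives $a+\varepsilon\in\mathcal M$. ∎

## 7. Spherical functions: proof of Theorem D

For $g\in\operatorname{Aut}\Omega_n$ and $g'\in\operatorname{Aut}\Omega_m$, write $g\sqcup g'\in\operatorname{Aut}\Omega_{n+m}$ for their disjoint union. The following criterion is standard [13, 16]. We include its proof.

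**Lemma 7.1.** *A positive definite $\mathbf L$-bi-invariant function $\varphi$ with $\varphi(1)=1$ is spherical if and only if $\varphi(g\sqcup g')=\varphi(g)\varphi(g')$ for all $g,g'$.*

*Proof.* Work in the cyclic representation of $\varphi$, with cyclic vector $v$. Let $\Pi$ be the projection onto the $\mathbf L$-fixed vectors. Let $\theta_n\in\mathbf L$ exchange $i$ and $n+i$ for $i\le n$.

For large $n$ we have $g\theta_ng'\in\mathbf L(g\sqcup g')\mathbf L$. So $\theta_n$ converges weakly to a self-adjoint operator $T$ with
$$\langle Tg'v,g^{-1}v\rangle=\varphi(g\sqcup g').$$
By bi-invariance, the range of $T$ is $\mathbf L$-fixed. Also $T$ fixes every $\mathbf L$-fixed vector. Hence $T=\Pi$, and $\varphi$ is multiplicative exactly when $\Pi$ has rank one.

We also get $\Pi g\Pi g'\Pi=\Pi(g\sqcup g')\Pi$, so the operators $\Pi g\Pi$ commute. In an irreducible representation they span a weakly dense set of operators on $\operatorname{ran}\Pi$, so $\Pi$ has rank one. Conversely, if $\Pi$ has rank one, every operator commuting with $\mathbf G$ preserves $\mathbb Cv$ and is therefore scalar. ∎

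Each $\varphi_\psi$ is positive definite and multiplicative. It is bi-invariant because $\psi$ is even and $\Gamma$-invariant. So it is spherical. Conversely, let $\varphi$ be spherical, with vector $v$.

**The category.** Consider directed diagrams with two kinds of vertices. A *source* has outgoing edges indexed by $\Omega$, and a *sink* has incoming edges indexed by $\Omega$. In both cases the indexing is taken up to $\Gamma$. Every edge runs from a source or an input to a sink or an output, and respects sorts.

A closed diagram with $n$ sources has $n$ sinks, and is the same thing as a double coset of $\Gamma\wr S_n$ in $\operatorname{Aut}\Omega_n$. Take complex linear combinations of diagrams, and replace closed components by their values under $\varphi$. The adjoint reverses all edges, which is consistent because $\varphi(g^{-1})=\overline{\varphi(g)}$.

The resulting category $\mathcal D$ is generated by bijections and the single source $t:\emptyset\to\Omega$. So it satisfies condition (2) of Lemma 3.5, with $J=\emptyset$. By multiplicativity,
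$$(t^{\otimes n})^*\,g\,t^{\otimes n}=\varphi(g)\qquad(g\in\operatorname{Aut}\Omega_n).\tag{7.1}$$

**Positivity.** A nonzero vector has target isomorphic to some $\Omega_r$. Since $t^*t=1$, we can write it, with a common $m$, as
$$x=\sum_ic_ix_i,\qquad x_i=\big(1_{\Omega_r}\otimes(t^{\otimes m})^*\big)\,g_i\,t^{\otimes(r+m)},\qquad g_i\in\operatorname{Aut}\Omega_{r+m}.$$
Choose disjoint $m$-element sets $M_1,M_2,\dots$ of integers greater than $r$. Let $g_i^{(a)}\in\mathbf G$ be $g_i$ with the indices $r+1,\dots,r+m$ replaced by those of $M_a$.

For $a\ne b$, the element $g_i^{(a)}$ fixes $M_b\times\Omega$, and $g_j^{(b)}$ fixes $M_a\times\Omega$. The closed diagram of $(g_j^{(b)})^{-1}g_i^{(a)}$ is therefore that of $x_j^*x_i$. Thus $\langle g_i^{(a)}v,g_j^{(b)}v\rangle=x_j^*x_i$, and
$$0\le\Big\|\frac1N\sum_{a=1}^N\sum_ic_i\,g_i^{(a)}v\Big\|^2=x^*x+O(1/N).$$
So condition (1) holds. Let $\mathcal C$ be the completion.

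**Existence.** Take a Fock representation $(K,\Phi)$ of $\mathcal C$ from Theorem 3.1, and put $\psi=\Phi(t)$. This is an even $\Gamma$-invariant unit vector, and (7.1) gives $\varphi=\varphi_\psi$.

**Uniqueness.** Let $(K,\psi)$ be minimal with $\varphi_\psi=\varphi$. Let $\mu_n$ denote multiplication by $\psi^{\otimes n}$. Every diagram has the form $(1\otimes t^{\otimes m})^*\sigma(1\otimes t^{\otimes n})$ for a bijection $\sigma$. Represent it by $\mu_m^*\sigma\mu_n$.

This is well defined because $\psi^{\otimes n}$ is $\Gamma\wr S_n$-invariant. In $F_K$ we have $\mu_m^*(\xi\eta)=(\mu_m^*\xi)\eta$ whenever the contracted labels all belong to $\xi$. Hence the assignment respects composition and products, and closed components act by their values under $\varphi$. We obtain a minimal Fock representation of $\mathcal C$ with $\Phi(t)=\psi$. By Theorem 3.1, any two of these are isomorphic.

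**Approximation.** By continuity we may assume that $K$ is finite-dimensional and vanishes on large sets. Choose a finite-dimensional super Hilbert space $W$ with large even and odd parts. Then $W^{\otimes B}$ contains many copies of the regular representation of $\operatorname{Aut}B$ in each parity. So there are even equivariant isometric embeddings $K[B]\subset W^{\otimes B}$.

Define $\iota_N$ by (2.1). It is even, equivariant and multiplicative. The component count in Proposition 2.1, applied to two vertices, gives $\langle\iota_N\xi,\iota_N\eta\rangle\to\langle\xi,\eta\rangle$. Hence the unit vectors
$$\psi_N=\iota_N\psi/\|\iota_N\psi\|\in(W\otimes\mathbb C^N)^{\otimes\Omega}$$
satisfy $\varphi_{\psi_N}\to\varphi_\psi$ pointwise. ∎
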